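\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\EE}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Nm}{Nm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\title{Van der Waerden's problem for the root height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\geq3$ we prove an asymptotic formula, with a power saving,
for the number of monic integral polynomials of degree $n$ and root height
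at most $H$ whose Galois group is not $S_n$. Reducible polynomials give the
main term, except in degree four, where a dihedral family also contributes.
For large $n$, the proportion of polynomials that are irreducible with
group other than $S_n$ is $O(H^{-(n\log n)/25})$. We also obtain an
asymptotic formula for every maximal imprimitive Galois group.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $f=x^n+a_1x^{n-1}+\cdots+a_n$ be an integral polynomial with root height
$H(f)=\max_i|a_i|^{1/i}$. About $2^nH^N$ such polynomials have
$H(f)\leq H$, where
\[
N=\tfrac12n(n+1).
\]
We ask how their Galois groups are distributed. O'Desky \cite{OD} used the
height zeta function of a toric variety to count those with cyclic Galois
group and linearly independent roots, and found the order of growth $H^n$.
This paper treats all proper subgroups of $S_n$ together.

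For the coefficient height $\max_i|a_i|$ the question is due to van der
Waerden \cite{vdW}. His conjectured upper bound was proved by
Chow--Dietmann \cite{CD} for $n\leq4$ and by Bhargava \cite{Bh} for all
$n$. The strong form of the conjecture says that almost all polynomials
with group other than $S_n$ are reducible. Anderson, Chow, Dietmann,
Hokken, Koymans, Lemke Oliver, Sawin and Shusterman connected it with a
twisted Chowla conjecture over function fields, and it has since been
established for $n\geq6$. For these developments we rely on the account in
\cite{UBL}.

Those results do not answer the question for the root height. Here the
reducible polynomials have density about $H^{-(n-1)}$, in a box whose
shortest side has length of order $H$. The usual quantitative forms of
Hilbert's irreducibility theorem, applied to the longest side, save only
$H^{n/2}$. This is the saving obtained for square discriminants by
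Larson--Rolen \cite{LR}; see \cite{CD2} for other individual groups and
\cite{CLR} for general thin sets with weighted heights. Bhargava's bound
$X^{n/4+\varepsilon}$ for the number of $A_n$-fields of discriminant at
most $X$ corresponds to a saving of $H^{n-1-\varepsilon}$, which just fails
to separate the irreducible polynomials from the reducible ones.

Our first theorem solves the problem in every degree $n\geq3$. For
$1\leq k<n$, let $\kappa_{n,k}$ be the volume of the compact set of pairs
$(g,h)$ of monic real polynomials of degrees $k$ and $n-k$ with
$H(gh)\leq1$.

\begin{theorem}\label{thm:main}
Let $n\geq3$, and let $E_n(H)$ be the number of monic integral polynomials
of degree $n$ and root height at most $H$ whose Galois group is not $S_n$.
Then
\[
E_n(H)=c_nH^{\frac12n(n-1)+1}
+O\bigl(H^{\frac12n(n-1)+\frac12+\varepsilon}\bigr),
\qquad
c_n=\begin{cases}\kappa_{n,1}&\text{if }n\neq4,\\
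\kappa_{4,1}+4&\text{if }n=4.\end{cases}
\]
The reducible polynomials contribute $\kappa_{n,1}$ to $c_n$.
\end{theorem}

So the strong form of van der Waerden's conjecture holds for the root height
exactly when $n\neq4$. The extra quartics are the polynomials
\begin{equation}\label{eq:quartic}
(x^2+ux)^2+v(x^2+ux)+w=x^4+2ux^3+(u^2+v)x^2+uvx+w,
\end{equation}
almost all of which have dihedral Galois group. The region of real
$(u,v,w)$ where this polynomial has root height at most $1$ has volume $4$.

In large degree we can save much more than the length of any side of the
box.

\begin{theorem}\label{thm:large}
For all sufficiently large $n$, the number of irreducible monic integral
polynomials of degree $n$ and root height at most $H$ whose Galois group is
not $S_n$ is
\[
O\bigl(H^{N-\frac1{25}n\log n}\bigr).
\]
\end{theorem}

This extends the main term of Theorem~\ref{thm:main} to a sequence of
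increasingly rare events.

\begin{corollary}\label{cor:levels}
Let $n$ be sufficiently large and let $1\leq k\leq\frac1{30}\log n$.
Consider the monic integral polynomials of degree $n$ which have no
irreducible factor of degree greater than $n-k$ with full symmetric Galois
group. The number of these with root height at most $H$ is
$(\kappa_{n,k}+o(1))H^{N-k(n-k)}$.
\end{corollary}

The proof of Theorem~\ref{thm:main} starts from Bhargava's sieve at the
ramified primes \cite{Bh}, and gains a further power of $H$ because
$\disc f$ is the field discriminant times a square. We apply this sieve
only to the shortest generator of each field, which is the element used by
Schmidt \cite{Sch}. The field discriminant is then automatically large
compared with the height, so no bound on the number of fields is needed.

For Theorem~\ref{thm:large} we take a high moment in the square sieve and
apply the $q$-analogue of van der Corput's method many times.
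Heath-Brown--Pierce \cite{HBP} combined the sieve with one such
differencing step for smooth cyclic covers, and repeated differencing is
used in \cite{GR,DW}. We are left with Gowers norms of the M\"obius function
on short intervals in $\FF_p[x]$, where we must save a large power of $p$.
This is Theorem~\ref{thm:gowers}, proved by a calculation in local
cohomology. The use of M\"obius correlations in van der Waerden's problem
is due to the eight authors named above, whose topological input is an
$h$-principle. Cohomological estimates in short intervals appear in
\cite{HM,Saw}, and uniformity for fixed $p$ is studied in \cite{BL,Me,MR}.

We do not determine the true order of growth for $A_n$, and we do not
expect Theorem~\ref{thm:large} to be sharp. For even $n$, the next theorem
gives the lower bound $\gg H^{n^2/4+n/2+1}$ for the number of irreducible
polynomials with group other than $S_n$.

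\subsection{Imprimitive polynomials}

The maximal imprimitive subgroups of $S_n$ are the groups $S_k\wr S_m$,
which preserve $m$ blocks of size $k$. By a \emph{composition of type
$(k,m)$} we mean a polynomial $g(h(x))$ with $g,h$ monic and integral,
$\deg g=m$, $\deg h=k$ and $h(0)=0$.

\begin{theorem}\label{thm:wreath}
Let $n=km$ with $k,m\geq2$, and put
\[
a=\tfrac12n(k+1),\qquad b=\tfrac12n(m+1)+\tfrac12k(k-1).
\]
The number of monic integral polynomials of degree $n$ and root height at
most $H$ with Galois group $S_k\wr S_m$ is asymptotic to
\[
\begin{cases}
\rho H^b&\text{if }k\leq m,\\
(\rho+\sigma)H^a&\text{if }k=m+1\text{, in which case }a=b,\\
\sigma H^a&\text{if }k\geq m+2,
\end{cases}
\qquad\text{where}\quad
\sigma=\sum_F\frac{v_F}{|\mathrm{Aut}\,F|\,|d_F|^{k/2}}.
\]
\end{theorem}

In these constants:
\begin{itemize}
\item[--] $\rho$ is the volume of the set of real pairs $(g,h)$ of the above
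shape with $H(g\circ h)\leq1$,
\item[--] $F$ runs over the isomorphism classes of fields of degree $m$
with group $S_m$, and $d_F$ is the discriminant of $F$,
\item[--] $v_F$ is the volume of the set of monic $q\in(F\otimes\RR)[x]$ of
degree $k$ with $H(\Nm q)\leq1$, for the measure on $F\otimes\RR$ giving
$O_F$ covolume $|d_F|^{1/2}$. It depends only on $k$ and the signature of
$F$.
\end{itemize}

\subsubsection{Malle's conjecture}

For regular permutation groups, an argument of Bhargava recorded in
\cite{OD} predicts the number of polynomials by counting lattice points in
each field and summing over the fields with the help of Malle's conjecture.
The constant $\sigma$ is a sum of the same kind, taken over subfields, and
we prove that it converges for $k>m$. When $k\leq m+1$, summing over the
subfields in this way gives the wrong answer: it misses the compositions,
which are spread thinly over a growing set of fields.

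\subsubsection*{Notation}

Implied constants may depend on $n$ and $\varepsilon>0$, and the value of
$\varepsilon$ may change from line to line. The \emph{house} of an
algebraic integer is the largest absolute value of its conjugates. It is
comparable to the root height of the minimal polynomial. For irreducible
$f$ we put $K_f=\QQ[x]/(f)$ and write $d_f$ for its discriminant. The
\emph{index} $\ind f$ of a polynomial over a field is its degree minus its
number of distinct roots in an algebraic closure. Averages are written
$\EE$.

\section{Factors and subfields}

We use two standard facts. First, if the coordinates of a compact
semialgebraic set of volume $v$ are dilated by $H^{w_1},\dots,H^{w_d}$ with
all $w_i\geq1$, then the resulting set contains $(v+O(1/H))H^{\sum w_i}$
lattice points \cite{Dav}. Second, a thin set contains only
$o(H^{\sum w_i})$ of these points. This form of Hilbert's irreducibility
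theorem holds because a thin set has arbitrarily small density modulo a
suitable fixed integer \cite[\S3.6]{Ser}.

By the first fact, the number of pairs $(g,h)$ of monic integral
polynomials of degrees $k$ and $n-k$ with $H(gh)\leq H$ is
\begin{equation}\label{eq:pairs}
(\kappa_{n,k}+O(1/H))H^{N-k(n-k)}.
\end{equation}

\subsection{Short generators}

For a number field $F\neq\QQ$, let $\lambda(F)\geq1$ be the least house of
a nonzero element of $O_F$ with trace zero. Call $F$ \emph{primitive} if
its only proper subfield is $\QQ$.

\begin{lemma}\label{lem:short}
Let $F$ have degree $m\geq2$, and let $Y,T\geq1$.
\begin{enumerate}
\item We have $|d_F|\gg\lambda(F)^{2m-2}$.
\item There are $O(Y(1+Y/\lambda(F))^{m-1})$ elements of $O_F$ with house
at most $Y$. If one of them is irrational, then $\lambda(F)\ll Y$.
\item There are $O(T^{(m-1)(m+2)/2})$ primitive fields of degree $m$ with
$\lambda\leq T$.
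\end{enumerate}
\end{lemma}

\begin{proof}
The trace-zero lattice has rank $m-1$ and covolume $O(|d_F|^{1/2})$, so (1)
follows from Minkowski's theorem. An element $\beta$ is determined by
$\mathrm{Tr}\,\beta$ and the trace-zero element $m\beta-\mathrm{Tr}\,\beta$.
Distinct trace-zero integers are at distance at least $\lambda(F)$, which
gives (2). A primitive field is generated by any nonzero element of trace
zero, and there are $O(T^{2+3+\cdots+m})$ possible minimal polynomials for
such an integer of house at most $T$. This gives (3).
\end{proof}

\subsection{Counting imprimitive polynomials}

Fix $n=km$ with $k,m\geq2$. In a composition $f=g\circ h$, the coefficients
of $h$ are polynomials in $a_1,\dots,a_{k-1}$, and the roots of $g$ are the
values of $h$ at the roots of $f$. So $f$ determines $(g,h)$, and the
region defining $\rho$ is compact. The $i$th coefficients of $h$ and $g$
have weights $i$ and $ki$. Hence the number of compositions of type $(k,m)$
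with root height at most $H$ is
\begin{equation}\label{eq:comp}
(\rho+O(1/H))H^b.
\end{equation}
Define
\[
\phi(\tau)=\tfrac12k(k+1)+(m-1)\Bigl(\tfrac12(m+2)\tau
+\sum_{i=1}^k\max(i-\tau,0)\Bigr).
\]
This function is convex and is not affine on $[0,k]$. We have
\begin{equation}\label{eq:phi}
\phi(0)=a,\quad\phi(k)=b,\quad\phi(k-1)<\max(a,b),\quad
b-a=\tfrac12k(m-1)(m+1-k).
\end{equation}

\begin{proposition}\label{prop:imprim}
Let $T=H^\tau\geq1$. Consider the irreducible $f$ with $H(f)\leq H$ which
are not compositions of type $(k,m)$, and for which $K_f$ contains a
primitive field $F$ of degree $m$ with $T\leq\lambda(F)<2T$. There are
$O(H^{\phi(\tau)})$ of them, and there are none unless $T\ll H^{k-1}$.
\end{proposition}

\begin{proof}
We have $f=\Nm(x^k+\beta_1x^{k-1}+\cdots+\beta_k)$, where $\beta_i\in O_F$
has house $O(H^i)$. By Lemma~\ref{lem:short}, the number of choices for
$F,\beta_1,\dots,\beta_k$ is
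\[
\ll T^{(m-1)(m+2)/2}\prod_{i=1}^kH^i(1+H^i/T)^{m-1}\ll H^{\phi(\tau)}.
\]
If $\beta_1,\dots,\beta_{k-1}$ were all rational, then $f$ would be a
composition with $g(y)=\Nm(y+\beta_k)$. So one of them is irrational, and
$T\ll H^{k-1}$.
\end{proof}

\begin{corollary}\label{cor:imprim}
The number of irreducible $f$ with $H(f)\leq H$ and imprimitive Galois
group is $O(H^{n^2/4+n/2+1}\log H)$. For $n=4$, all but $O(H^6\log H)$ of
them are compositions.
\end{corollary}

\begin{proof}
A minimal subfield $F\neq\QQ$ of $K_f$ is primitive. Sum
Proposition~\ref{prop:imprim} over dyadic $T$, and use \eqref{eq:comp} and
the convexity of $\phi$. For $2\leq k\leq n/2$, both $a$ and $b$ are at
most $n^2/4+n/2+1$. (For $b$, which is convex in $k$ when $n$ is fixed, it
suffices to check the endpoints.) For $n=4$ we have $\phi(0)=\phi(1)=6$.
\end{proof}

\subsection{Proof of the theorem on imprimitive polynomials}

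The generic composition is $\prod_{j=1}^m(h(x)-y_j)$, where the roots $y_j$
of $g$ are algebraically independent. For generic $h$, the polynomial
$h(x)-y$ has geometric monodromy group $S_k$ over the $y$-line. So the
generic composition has group $S_k\wr S_m$. By \eqref{eq:comp} and
Hilbert's theorem, the compositions contribute $(\rho+o(1))H^b$.

If $k\leq m$, then $a<b$. By \eqref{eq:phi} and
Proposition~\ref{prop:imprim}, the other polynomials contribute $o(H^b)$.

Now let $k>m$, so that $\phi(k-1)<a$. By convexity there is $\eta>0$ with
$\phi(\tau)\leq a-\eta\tau$ on $[0,k-1]$. A polynomial with group
$S_k\wr S_m$ determines its subfield $F$ of degree $m$, because this group
has only one nontrivial block system. Those which are not compositions and
have $\lambda(F)\geq T_0$ number $O(H^aT_0^{-\eta})$.

Fix one of the finitely many $S_m$-fields with $\lambda(F)<T_0$. There are
$(v_F|d_F|^{-k/2}+o(1))H^a$ monic $q\in O_F[x]$ of degree $k$ with
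$H(\Nm q)\leq H$. Over the normal closure of $F$, the $m$ conjugates of the
generic $q$ are independent generic polynomials. So for almost all $q$ the
norm has group $S_k\wr S_m$ and is not a composition. Each such norm $f$
arises from exactly $|\mathrm{Aut}\,F|$ polynomials $q$, one for each
embedding $F\to K_f$. The uniform bound $O(H^a)$ shows that the series
$\sigma$ converges. Letting $T_0\to\infty$ proves
Theorem~\ref{thm:wreath}.\qed

\section{Primitive polynomials in every degree}

\subsection{Preliminaries on ramification}

The first two lemmas are forms of arguments in \cite{Bh}.

\begin{lemma}\label{lem:finite}
Let $1\leq k<n$ and $n-k<i\leq n$. There is a polynomial
$R_{k,i}\in\ZZ[a_1,\dots,a_{n-k}][a_i]$, whose leading coefficient in $a_i$
is a nonzero integer, which vanishes at every monic polynomial of degree
$n$ and index at least $k$ over any field.
\end{lemma}

\begin{proof}
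Put $r=n-k$. Such a polynomial has the form $\prod_{j=1}^r(x-x_j)^{e_j}$
for positive integers $e_j$ with sum $n$. Fix the $e_j$ and regard the
coefficients as forms in $x_1,\dots,x_r$. If $a_1=\cdots=a_r=0$ at a
complex point, then $\sum_je_jx_j^l=0$ for $1\leq l\leq r$. Grouping equal
values of the $x_j$ and using a Vandermonde determinant, we see that all
$x_j$ vanish. Hence $\QQ[x_1,\dots,x_r]$ is integral over
$\QQ[a_1,\dots,a_r]$. Take an integral equation for $a_i$, clear
denominators, and multiply over all choices of the $e_j$.
\end{proof}

In particular, for fixed $a_1,\dots,a_{n-k}$ and squarefree $C$, the
congruence $R_{k,i}\equiv0\pmod C$ confines $a_i$ to $O(C^\varepsilon)$
residue classes. Given $a_1,\dots,a_{n-1}$, put
\[
\Delta(t)=\disc(x^n+a_1x^{n-1}+\cdots+a_{n-1}x+t).
\]
We have $\Delta(a_n+t)=\pm n^n\prod_{f'(\beta)=0}(f(\beta)+t)$. So in
characteristic zero or $p>n$, the multiplicity of $a_n$ as a root of
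$\Delta$ is $\ind f$.

\begin{lemma}\label{lem:ram}
Let $f$ have primitive Galois group $G$, and let $p>n$ divide $d_f$. Then
$v_p(d_f)\leq\ind(f\bmod p)$. If $G\neq S_n$, then $v_p(d_f)\geq2$. If
$G\neq A_n,S_n$, then $v_p(d_f)\geq\lfloor\sqrt n\rfloor$.
\end{lemma}

\begin{proof}
The ramification is tame, so $n-v_p(d_f)$ is the number of cycles of a
generator of inertia. Roots in the same cycle have the same reduction,
which proves the first claim. A primitive group containing a transposition
is $S_n$, which proves the second. The third follows from the theorem of
Liebeck--Saxl \cite[Corollary~3]{LS}: in a primitive group other than $A_n$
and $S_n$, every nontrivial element moves more than $2(\sqrt n-1)$ points.
\end{proof}

For irreducible $f$, let $C_j$ be the product of the primes $p>n$ with
$v_p(d_f)\geq j$. Since $v_p(d_f)$ is bounded for $p\leq n$,
\begin{equation}\label{eq:C}
|d_f|\asymp C_1C_2\cdots C_{n-1},\qquad C_{j+1}\mid C_j.
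\end{equation}
If the group is primitive, then $C_j$ divides $R_{j,i}(f)$ for all
$i>n-j$.

\begin{lemma}\label{lem:squares}
Let $P\in\ZZ[t]$ be nonconstant and without repeated roots, with degree at
most $n$ and coefficients of size $H^{O(1)}$. For $1\leq T\leq H^{O(1)}$,
the value $P(t)$ is a square for $O(H^\varepsilon T^{1/2})$ integers
$|t|\leq T$.
\end{lemma}

\begin{proof}
For all but $O(\log H)$ primes $p$, the reduction of $P$ is nonconstant and
squarefree, and Weil's bound shows that $P(t)$ is a nonresidue for at least
$p/3$ classes $t$ modulo $p$. The large sieve \cite[Chapter~7]{IK} with the
primes up to $Q=H^\varepsilon T^{1/2}$ bounds the count by
$O((T+Q^2)Q^{-1}\log H)$.
\end{proof}

\subsection{Counting fields by their shortest generator}

\begin{proposition}\label{prop:fields}
Let $n\geq3$. The number of fields $K$ of degree $n$ with primitive Galois
group other than $S_n$ and $H\leq\lambda(K)<2H$ is
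$O(H^{N-n-\frac12+\varepsilon})$.
\end{proposition}

\begin{proof}
We count the minimal polynomials $f$ of shortest trace-zero integers. By
Lemma~\ref{lem:short}(1) they satisfy
\[
a_1=0,\qquad a_i\ll H^i,\qquad|d_f|\gg H^{2n-2}.
\]
There are $O(H^{N-n-1})$ tuples $(a_2,\dots,a_{n-1})$. Put $R=R_{2,n-1}$,
which depends only on this tuple. By Lemma~\ref{lem:ram} we have $C_1=C_2$,
and we call this number $C$. Each value of $C$ allows $O(H^\varepsilon)$
values of $d_f$.

\medskip\noindent\emph{Case 1: $R\neq0$.}
No complex value of the constant term gives index at least $2$, so $\Delta$
has no repeated roots. Fix the tuple and $d_f$. Since $C\mid\Delta(a_n)$,
the coefficient $a_n$ lies in one of $O(H^\varepsilon)$ progressions
$u+Ct$ with $0\leq u<C$. Moreover $d_f\Delta(u+Ct)$ is a square. By
Lemma~\ref{lem:squares}, the number of possible $a_n$ is
\begin{equation}\label{eq:an}
\ll H^\varepsilon(1+H^n/C)^{1/2}.
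\end{equation}

Suppose first that $C\geq H^{n-1}$. As $C\mid R$, each tuple allows
$O(H^\varepsilon)$ values of $d_f$. By \eqref{eq:an} the total is
$O(H^{N-n-\frac12+\varepsilon})$.

Suppose next that $C<H^{n-1}$. This time we fix $d_f$ first and choose
$a_2,\dots,a_{n-1}$ in order. The congruence $R_{j,n+1-j}\equiv0$ confines
$a_{n+1-j}$ to $O(H^\varepsilon)$ classes modulo $C_j$. So there are
$O(H^{N-n-1+\varepsilon}/\Pi)$ tuples, where
\[
\Pi=\prod_{j=2}^{n-1}\min(C_j,H^{n+1-j}).
\]
We claim that $\Pi\gg H^{n-1}$. If each minimum equals $C_j$, then
$\Pi\gg|d_f|/C\gg H^{n-1}$ by \eqref{eq:C}. Otherwise $C_j>H^{n+1-j}$ for
some $j$. The factors numbered $2,\dots,j$ are then all at least
$H^{n+1-j}$, and $(j-1)(n+1-j)\geq n-1$. This proves the claim. By
\eqref{eq:an}, the total is
\[
\ll H^{N-2n+\varepsilon}\sum_{C<H^{n-1}}(H^n/C)^{1/2}
\ll H^{N-n-\frac12+\varepsilon}.
\]

\medskip\noindent\emph{Case 2: $R=0$ and $\Delta$ has a simple root.}
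The equation $R=0$ leaves $O(1)$ values of $a_{n-1}$ once the earlier
coefficients are chosen, so there are $O(H^{N-2n})$ tuples. Fix one, and
let $P\in\ZZ[t]$ be an irreducible factor of $\Delta$ vanishing at a simple
root. The integer $M=n!\operatorname{Res}(P,\Delta')$ is nonzero and of
size $H^{O(1)}$.

Suppose $p\nmid M$ and $p\mid P(a_n)$. Then $a_n$ is a simple root of
$\Delta$ modulo $p$, so $f\bmod p$ has index one and $p\nmid d_f$ by
Lemma~\ref{lem:ram}. Therefore $v_p(P(a_n))=v_p(\disc f)$ is even. It
follows that $eP(a_n)$ is a square for some positive or negative divisor
$e$ of $M$. Lemma~\ref{lem:squares} leaves $O(H^{n/2+\varepsilon})$ values
of $a_n$, and the total is $O(H^{N-3n/2+\varepsilon})$.

\medskip\noindent\emph{Case 3: $R=0$ and $\Delta$ has no simple root.}
If $n=3$, then $f=x^3+a_3$, which has group $S_3$ when it is irreducible.
So let $n\geq4$. The map sending $(a_2,\dots,a_n)$ to the nonleading
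coefficients of $\disc(f+t)$, as a polynomial in $t$, is weighted
homogeneous. It vanishes only when $\ind f=n-1$, that is, when $f=x^n$.
Hence it is a finite map.

The monic polynomials of degree $n-1$ without a simple root form a set of
dimension at most $(n-1)/2$. Its preimage obeys the same bound and is
invariant under changes of $a_n$. So our tuples lie in a fixed variety of
dimension at most $(n-3)/2<n-3$. Thus $(a_2,\dots,a_{n-2})$ lies on a fixed
hypersurface, which saves at least $H^2$. Together with $R=0$ this leaves
$O(H^{N-2n-2})$ tuples, and hence $O(H^{N-n-2})$ polynomials.
\end{proof}

By Lemma~\ref{lem:short}(1), the proposition also gives the bound
$O(X^{\frac n4-\frac1{4n-4}+\varepsilon})$ for the number of these fields
with $|d_K|\leq X$.

\subsection{Proof of the main theorem in every degree}

If $f$ is irreducible and $H(f)\leq H$, then $\lambda(K_f)\ll H$. By
Lemma~\ref{lem:short}(2) and Proposition~\ref{prop:fields}, the number of
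such $f$ with primitive group other than $S_n$ is
\[
\ll\sum_{T=2^j\ll H}T^{N-n-\frac12+\varepsilon}\,H\,(H/T)^{n-1}
\ll H^{N-n+\frac12+\varepsilon},
\]
because $N-n-\frac12>n-1$ for $n\geq3$.

By \eqref{eq:pairs}, there are $O(H^{N-n})$ polynomials with a factor of
degree between $2$ and $n-2$. For $n\geq4$ these include the polynomials
with two integer roots. For $n=3$ the latter split completely and number
$O(H^3)=O(H^{N-n})$. So \eqref{eq:pairs} with $k=1$ shows that there are
$\kappa_{n,1}H^{N-n+1}+O(H^{N-n})$ reducible polynomials.

For $n\geq5$ we have $n^2/4+n/2+1\leq N-n$, so the imprimitive polynomials
are negligible by Corollary~\ref{cor:imprim}. For $n=3$ there are none. For
$n=4$ it remains to count the compositions \eqref{eq:quartic}. There are
$4H^7+O(H^6)$ of them, and none has group $S_4$. Only $O(H^4)$ have an
integer root, since the root together with $u,v$ determines $w$, so only
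$O(H^6)$ are reducible. As $N-n=\frac12n(n-1)$, this proves
Theorem~\ref{thm:main}.\qed

\section{Uniformity of the M\"obius function}

Write $F[x]_{<m}$ for the polynomials of degree less than $m$ over a field
$F$, and $\mu$ for the M\"obius function of $\FF_p[x]$. For odd $p$ and
monic $f$ of degree $n$, Pellet's formula says that
$\mu(f)=(-1)^n\bigl(\frac{\disc f}p\bigr)$.

\begin{theorem}\label{thm:gowers}
Let $\ell_1,\dots,\ell_J$, with $J\geq2$, be pairwise linearly independent
integral linear forms in $s$ variables. Let $A\geq1$ be an integer and
suppose $5JA\leq m\leq n$. For every odd prime $p$ and every monic
$P\in\FF_p[x]$ of degree $n$,
\[
\EE_{v\in(\FF_p[x]_{<m})^s}\prod_{i=1}^J\mu(P+\ell_i(v))\ll p^{-A/(2J)}.
\]
The implied constant depends only on $n$ and the forms.
\end{theorem}

\subsection{Passing to a cone}

Until \S\ref{sec:gowersproof} we work over $\CC$, with constructible sheaves
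of $\QQ$-vector spaces in the classical topology. Fix a monic $P\in\CC[x]$
of degree $n$. Put
\[
V=(\CC[x]_{<m})^s,\qquad X=\CC\times V,\qquad d=\dim X=sm+1.
\]
For $y=(t,v)\in X$, define the monic polynomials
\[
F_i(y)=t^nP(x/t)+\ell_i(v),
\qquad\text{and put}\qquad\delta(y)=\prod_i\disc F_i(y).
\]
On $W=\{t\delta\neq0\}$, let $\cL$ be the rank one local system on which
monodromy acts as it does on $\sqrt\delta$. Let $\cF$ be its extension by
zero to $X$, and let $U$ be the fibre of $W$ over $t=1$.

The group $\CC^\times$ acts on $X$ by $u\cdot(t,v)=(ut,u^nv(x/u))$. This
action has positive weights and multiplies the roots of each $F_i$ by $u$.
As $\delta$ has even weight, $W\cong\CC^\times\times U$ and $\cL$ is pulled
back from $U$.

\subsection{Local cohomology along square divisors}

We use Arnold's filtration by square divisors \cite{Ar}, applied to $F_1$
alone. Let $Z_j\subset X$ be the closed cone where $F_1$ is divisible by
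the square of a monic polynomial of degree $j$. Put
\[
\cK_j=R\underline\Gamma_{Z_j}\cF,\qquad T_j=Z_j-Z_{j+1},\qquad
X^\circ=X-\{0\}.
\]
Thus $\cK_j$ is the local cohomology complex of $\cF$ along $Z_j$, and
$\cK_0=\cF$. Say that a complex $\cK$ has \emph{level at most $e$} if
$\dim\supp\cH^k(\cK)\leq e-k$ for every $k$ with $\cH^k(\cK)\neq0$. Artin's
vanishing theorem says that derived direct image under an affine morphism
preserves this condition \cite[4.1.1]{BBD}. In particular, such a complex
on an affine variety has no cohomology above degree $e$.

\begin{lemma}\label{lem:artin}
The complex $\cK_A$ has level at most $d+A$. The natural map
$H^k(X^\circ,\cK_A)\to H^k(X^\circ,\cF)$ is surjective for $k\geq d+A$.
\end{lemma}

\begin{proof}
The pairs $(y,h)$ with $h$ monic of degree $j$ and $h^2\mid F_1(y)$ form an
affine scheme, which is finite and surjective over $Z_j$. The preimage of
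$T_j$ is the principal open subset $\disc(F_1/h^2)\neq0$. By Chevalley's
theorem on finite surjections, $T_j$ is affine. So the inclusion
$\iota\colon T_j\to X$ is an affine morphism. The triangle
\[
\cK_{j+1}\longrightarrow\cK_j\longrightarrow R\iota_*(\cK_j|_{T_j})
\longrightarrow\cK_{j+1}[1]
\]
now shows by induction that $\cK_j$ has level at most $d+j$.

For $j<A$ the origin lies in $Z_{j+1}$, so $T_j\subset X^\circ$. We obtain
an exact sequence
\[
H^k(X^\circ,\cK_{j+1})\longrightarrow H^k(X^\circ,\cK_j)\longrightarrow
H^k(T_j,\cK_j),
\]
whose last term vanishes for $k>d+j$.
\end{proof}

So far we have not used the monodromy of $\cL$. It forces the support of
$\cK_A$ to be smaller than $Z_A$, which has codimension $A$.

\begin{lemma}\label{lem:support}
The support of $\cK_A$ has codimension at least $A+A/J$ in $X$.
\end{lemma}

\begin{proof}
Let $Y$ be the set where some $F_i$ has index at least $2A$. For fixed $t$,
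the last $m$ coefficients of $F_i$ vary freely. So $Y$ has codimension at
least $2A$, by Lemma~\ref{lem:finite}.

Let $Y'\subset Z_A-Y$ be the set where each root of $F_1$ of multiplicity
exactly two is also a root of another $F_i$. At a point of $Y'$, let
$z_1,\dots,z_r$ be the multiple roots of $F_1$, with multiplicities
$e_1,\dots,e_r$. Let $r'$ be the number of $e_l$ equal to $2$. Some $F_i$
with $i\neq1$ vanishes at $r'/J$ or more of the $z_l$. For fixed $t$ and
$z_1,\dots,z_r$, these are at least $\sum e_l+r'/J$ affine linear
conditions on $v$. They are independent, because $\sum e_l<4A\leq m$ and
$\ell_1,\ell_i$ are linearly independent. Letting the $z_l$ vary, we find
that each such configuration has codimension at least
\[
\sum_l(e_l-1)+\frac{r'}J\geq
\Bigl(1+\frac1J\Bigr)\sum_l\Bigl\lfloor\frac{e_l}2\Bigr\rfloor
\geq A+\frac AJ.
\]
Here we used that $e-1\geq\frac32\lfloor e/2\rfloor$ for $e\geq3$.

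It remains to show that $\cK_A$ has zero stalk at each $y\in Z_A-Y-Y'$. At
such a point, $F_1$ has a root $z$ of multiplicity exactly two at which no
other $F_i$ vanishes. Let $g_i$ be the product of the factors
$(x-z')^{e}$ of $F_i(y)$, taken with their full multiplicities, over the
multiple roots $z'\neq z$. Then $\deg g_i<4A$. By Hensel's lemma, near $y$
there are unique holomorphic monic factorizations
\[
F_1=q\,g_1h_1,\qquad F_i=g_ih_i\quad(i\neq1),
\]
with $q(y)=(x-z)^2$. The factors in each product are coprime, and the $h_i$
are squarefree. Put $G=\prod_ig_i$ and $w=\disc q$. Then $\deg G<m$, and
$G(z)\neq0$ at $y$.

Choose $\xi\in\CC^s$ with $\ell_1(\xi)=1$, and consider the holomorphic
vector field $(0,G\xi)$ near $y$. Adding a multiple of $G\xi$ to $v$
changes each $F_i$ by a multiple of $g_i$. By uniqueness of the
factorizations, $t$ and all the $g_i$ are constant along the flow.
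Differentiating $F_1=qg_1h_1$ along the flow at $y$ gives
$G(z)=\dot q(z)g_1(z)h_1(z)$. Hence $\dot w=-4\dot q(z)\neq0$. So $y$ has a
neighbourhood $\Omega\times D$, where $\Omega$ is a ball, $D$ is a disc
with coordinate $w$, and $t$ and the $g_i$ are functions on $\Omega$.

On this neighbourhood, $\delta$ is $w\prod_i\disc g_i$ times the square of
a unit. Therefore $\cF=\mathcal G\boxtimes\mathcal M$, where $\mathcal G$
is a sheaf on $\Omega$ and $\mathcal M$ is the extension by zero of the
local system with monodromy $-1$ on $D^\times=D-\{0\}$. That local system
has no cohomology on a punctured disc. So $\mathcal M$ is also its derived
direct image, and $\cF$ is the derived direct image of its restriction to
$\Omega\times D^\times$.

On $\Omega\times D^\times$, the square divisors of $F_1$ are those of
$g_1$. Hence $Z_A$ meets this set in $Z'\times D^\times$ for a closed
analytic subset $Z'\subset\Omega$. Local cohomology commutes with derived
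direct image, so near $y$ we have
\[
\cK_A\cong(R\underline\Gamma_{Z'}\mathcal G)\boxtimes\mathcal M.
\]
The stalk at $y$ is zero because $w(y)=0$.
\end{proof}

\begin{proposition}\label{prop:vanish}
We have $H^k_c(U,\cL)=0$ for $k>2sm-A/J$.
\end{proposition}

\begin{proof}
Write $X^\circ\cong S\times\RR$, where $S=X^\circ/\RR_{>0}$ is a sphere.
Both $\cF$ and $\cK_A$ are pulled back from $S$. If $\cH^j(\cK_A)$ is
nonzero, its support is a cone, of complex dimension $e$ say. The last two
lemmas give
\[
e\leq d+A-j,\qquad e\leq d-A-A/J.
\]
The image of this cone in $S$ has real dimension at most $2e-1$. So
$H^i(X^\circ,\cH^j(\cK_A))$ can be nonzero only if
\[
i+j\leq2e-1+j\leq2d-A/J-1.
\]
Thus $H^k(X^\circ,\cK_A)=0$ for $k>2d-A/J-1$. These degrees exceed $d+A$,
so Lemma~\ref{lem:artin} gives the same vanishing for $\cF$. As $S$ is
compact,
\[
H^k_c(W,\cL)=H^k_c(X^\circ,\cF)\cong H^{k-1}(X^\circ,\cF)=0
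\qquad(k>2d-A/J).
\]
By the K\"unneth formula, $H^k_c(U,\cL)\otimes H^2_c(\CC^\times)$ is a
summand of $H^{k+2}_c(W,\cL)$. The proposition follows.
\end{proof}

\subsection{Proof of the uniformity theorem}\label{sec:gowersproof}

Let the coefficients of $P$ vary over the affine space
$\mathbb A^n_{\ZZ[1/2]}$. The varieties $U$ form a family $\pi$ over this
base, and $\sqrt\delta$ defines a rank one $\QQ_2$-sheaf $\cL$ on the total
space. The sheaves $R^k\pi_!\cL$ are constructible and commute with base
change. For $k>2sm-A/J$ they vanish at every complex point, by
Proposition~\ref{prop:vanish} and the comparison theorem. So their supports
lie over finitely many primes, which we absorb into the implied constant.

For the other primes, Pellet's formula and the trace formula express the
sum over $v$, up to sign, as the alternating sum of the traces of Frobenius
on the stalks of $R^k\pi_!\cL$ with $k\leq2sm-A/J$. These stalks have
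bounded dimension. By Deligne \cite[3.3.1]{De}, their eigenvalues have
absolute value at most $p^{k/2}$. The sum is therefore
$O(p^{sm-A/(2J)})$, which proves Theorem~\ref{thm:gowers}.\qed

\section{Polynomials of large degree}

\subsection{Differencing}

For a real function $\chi$ on $\FF_p^m$, the Gowers norm is defined by
\[
\|\chi\|_{U^j}^{2^j}=\EE_{v,h_1,\dots,h_j}\prod_{\omega\in\{0,1\}^j}
\chi\Bigl(v+\sum_i\omega_ih_i\Bigr).
\]

\begin{lemma}\label{lem:vdc}
Fix $m,k,M\geq1$ and a smooth compactly supported real function $w$ on
$\RR^m$. Let $B=Q^2$, and let $p,p_1,\dots,p_k$ be primes in $[Q,2Q]$ with
$p_i\neq p$ for all $i$. Let $\chi,\psi_1,\dots,\psi_k\colon\ZZ^m\to[-1,1]$
be periodic modulo $p,p_1,\dots,p_k$ respectively. Then
\[
S:=B^{-m}\sum_{v\in\ZZ^m}w(v/B)\chi(v)\prod_{i=1}^k\psi_i(v)
\ll\|\chi\|_{U^{k+1}}+Q^{-M}.
\]
\end{lemma}

\begin{proof}
Put $\Phi(v)=w(v/B)\chi(v)$. Replace $v$ by $v+\sum_jp_jh_j$ and average
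over $h_1,\dots,h_k\in\{0,\dots,p-1\}^m$. The shifts are $O(B)$, so only
$O(B^m)$ values of $v$ contribute. For fixed $v$, the factor
$\psi_i(v+\sum_jp_jh_j)$ does not depend on $h_i$. We remove these factors
one at a time by the Cauchy--Schwarz inequality, doubling the variable
$h_i$ at the $i$th step. With H\"older's inequality in $v$, this gives
\[
|S|^{2^k}\ll\EE_{h^0,h^1}\,B^{-m}\sum_v\prod_{\omega\in\{0,1\}^k}
\Phi\Bigl(v+\sum_jp_jh_j^{\omega_j}\Bigr).
\]
The product of the shifted weights is a smooth function of $v/B$ whose
support and derivatives are uniformly bounded. Since $p\leq2B/Q$, Poisson
summation modulo $p$ shows that the normalized sum over $v$ is
\[
\ll\Bigl|\EE_{v\in\FF_p^m}\prod_\omega
\chi\Bigl(v+\sum_j\omega_jp_j(h_j^1-h_j^0)\Bigr)\Bigr|+Q^{-2^kM}.
\]
The vectors $p_j(h_j^1-h_j^0)$ are independent and uniform modulo $p$. So
the mean square of the first term is $\|\chi\|_{U^{k+1}}^{2^{k+1}}$, and
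one more application of Cauchy--Schwarz proves the lemma.
\end{proof}

\subsection{Square discriminants}

\begin{proposition}\label{prop:square}
Let $r\geq1$ be an integer with $10r\cdot64^r\leq m\leq n$. Let
$P\in\ZZ[x]$ be monic of degree $n$, with coefficients of size $B^{O(1)}$.
The number of $v\in\ZZ[x]$ of degree less than $m$, with coefficients in
$[-B,B]$, for which $\disc(P+v)$ is a nonzero square is
$O(B^{m-r/2+\varepsilon})$.
\end{proposition}

\begin{proof}
Let $\cP$ be the set of primes in $[Q,2Q]$, where $Q=B^{1/2}$ is large. Put
$\chi_p(v)=\bigl(\frac{\disc(P+v)}p\bigr)$. Apply Theorem~\ref{thm:gowers}
to the $J=4^r$ forms in the definition of the $U^{2r}$ norm, with
$A=2rJ^2$. The hypothesis holds because $5JA=10r\cdot64^r$. We obtain
\[
\|\chi_p\|_{U^{2r}}\ll p^{-A/(2J^2)}=p^{-r}.
\]

A nonzero integer of size $B^{O(1)}$ has $O(1)$ prime factors in $\cP$. So
each $v$ being counted satisfies $\sum_{p\in\cP}\chi_p(v)\gg|\cP|$. Choose
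a smooth compactly supported $w\geq0$ equal to $1$ on $[-1,1]^m$. The count
is then
\[
\ll|\cP|^{-2r}\sum_vw(v/B)\Bigl(\sum_{p\in\cP}\chi_p(v)\Bigr)^{2r}.
\]
Expand the power. There are $O(|\cP|^r)$ tuples in which no prime occurs
exactly once, and each contributes $O(B^m)$. Each remaining tuple
contributes $O(B^mQ^{-r})$, by Lemma~\ref{lem:vdc} with $k=2r-1$ and $M=r$.
Hence the count is $O(B^m|\cP|^{-r})$, and $|\cP|\gg Q/\log Q$.
\end{proof}

\subsection{The other primitive groups}

These are handled by a geometric sieve, as in \cite{Bh}.

\begin{proposition}\label{prop:small}
For sufficiently large $n$, the number of $f$ with $H(f)\leq H$ and
primitive Galois group other than $A_n$ and $S_n$ is
$O(H^{N-\frac12n^{4/3}+\varepsilon})$.
\end{proposition}

\begin{proof}
By Lemke Oliver--Thorne \cite{LOT}, there are $O(X^{c(\log n)^2})$ fields
of degree $n$ with $|d_K|\leq X$, where $c$ is absolute. Each field gives
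$O(H^n)$ polynomials, by Lemma~\ref{lem:short}(2). So for large $n$ the
polynomials with $|d_f|\leq H^{n^{3/2}}$ are negligible.

Suppose $|d_f|>H^{n^{3/2}}$ and $H$ is large. Put
$k_0=\lfloor\sqrt n\rfloor$, so that $C_1=\cdots=C_{k_0}$ by
Lemma~\ref{lem:ram}. We claim that
\[
C_k\geq H^{n^{4/3}/k}\quad\text{for some }k\text{ with }k_0\leq k\leq n/2.
\]
Otherwise we could split the product in \eqref{eq:C} at $k_0$ and $n/2$ to
get $|d_f|\ll H^{n^{4/3}(\log n+3)}$. This is a contradiction for large
$n$.

Fix such a $k$ and fix $a_1,\dots,a_{n-k}$. Each remaining coefficient has
a range of length at least $H^{n/2}\geq H^{n^{4/3}/k}$. If $R_{k,i}(f)=0$
for all $i>n-k$, there are $O(1)$ ways to complete $f$, which saves at
least $H^{n^{4/3}}$. Otherwise choose an $i$ and a value of $a_i$ with
$R_{k,i}\neq0$. There are $O(H^\varepsilon)$ possibilities for its divisor
$C_k$. Each of the other $k-1$ coefficients then lies in $O(H^\varepsilon)$
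classes modulo $C_k$. This saves $H^{(k-1)n^{4/3}/k-\varepsilon}$, which is
enough.
\end{proof}

\subsection{Proof of the main theorem in large degree}

Corollary~\ref{cor:imprim} and Proposition~\ref{prop:small} give the bound
of Theorem~\ref{thm:large} for every transitive group other than $A_n$ and
$S_n$. For $A_n$, the discriminant is a nonzero square. Take
\[
m=\lfloor n/2\rfloor,\qquad B=H^{n/2},\qquad r=\lfloor\tfrac15\log n\rfloor.
\]
As $\log64<5$, we have $10r\cdot64^r\leq m$ for large $n$. Each of the last
$m$ coefficients has a range of length at least $B$. So the polynomials of
root height at most $H$ are covered by $O(H^NB^{-m})$ families $P+v$ as in
Proposition~\ref{prop:square}. The number with group $A_n$ is therefore
\[
\ll H^NB^{-r/2+\varepsilon}\ll H^{N-nr/4+\varepsilon}.
\]
Since $nr/4>\frac1{25}n\log n$ for large $n$, Theorem~\ref{thm:large}
follows.\qed

\begin{proof}[Proof of Corollary~\ref{cor:levels}]
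Suppose $f$ has an irreducible factor of degree $n'>n-k$ whose group is not
$S_{n'}$. This factor and its cofactor have root height $O(H)$. By
Theorem~\ref{thm:large}, there are $O(H^{N-(n'\log n')/25})$ such $f$, and
this is $O(H^{N-kn})$ for large $n$.

The remaining polynomials have no irreducible factor of degree greater than
$n-k$. As $n\geq3k$, they are exactly the polynomials with a factor of
degree between $k$ and $n/2$. By \eqref{eq:pairs}, degrees greater than $k$
in this range contribute $o(H^{N-k(n-k)})$. For degree $k$, almost all
pairs $(g,h)$ in \eqref{eq:pairs} have $h$ irreducible, and such a pair is
determined by its product.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ar} V.~I. Arnold. On some topological invariants of algebraic
functions. \emph{Trans. Moscow Math. Soc.}, 21:30--52, 1970.

\bibitem{BBD} A.~Beilinson, J.~Bernstein, and P.~Deligne. Faisceaux
pervers. \emph{Ast\'erisque}, 100, 1982.

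\bibitem{Bh} M.~Bhargava. Galois groups of random integer polynomials and
van der Waerden's conjecture. \emph{Ann. of Math. (2)}, 201:339--377, 2025.

\bibitem{BL} P.-Y. Bienvenu and T.~H. L\^e. Linear and quadratic uniformity
of the M\"obius function over $\FF_q[t]$. arXiv:1711.05358.

\bibitem{CLR} S.~Chan, D.~Loughran, and N.~Rome. Thin sets in weighted
projective stacks. arXiv:2602.05705.

\bibitem{CD} S.~Chow and R.~Dietmann. Enumerative Galois theory for cubics
and quartics. \emph{Adv. Math.}, 372:107282, 2020.

\bibitem{CD2} S.~Chow and R.~Dietmann. Enumerative Galois theory for number
fields. arXiv:2304.11991.

\bibitem{Dav} H.~Davenport. On a principle of Lipschitz. \emph{J. London
Math. Soc.}, 26:179--183, 1951; corrigendum, 39:580, 1964.

\bibitem{De} P.~Deligne. La conjecture de Weil. II. \emph{Publ. Math.
IH\'ES}, 52:137--252, 1980.

\bibitem{DW} Y.~Diao and L.~Wurzinger. Forms and polynomial covers in many
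variables. arXiv:2611.33114.

\bibitem{UBL} \emph{Enumerative Galois theory via uniform Bombieri--Lang}.
Preprint, arXiv:2612.46628.

\bibitem{GR} S.~W. Graham and C.~J. Ringrose. Lower bounds for least
quadratic nonresidues. In \emph{Analytic number theory}, volume~85 of
\emph{Progr. Math.}, pages 269--309. Birkh\"auser, 1990.

\bibitem{HM} D.~Hast and V.~Matei. Higher moments of arithmetic functions
in short intervals: a geometric perspective. arXiv:1604.02067.

\bibitem{HBP} D.~R. Heath-Brown and L.~B. Pierce. Counting rational points
on smooth cyclic covers. arXiv:1109.1455.

\bibitem{IK} H.~Iwaniec and E.~Kowalski. \emph{Analytic number theory}.
American Mathematical Society, 2004.

\bibitem{LR} E.~Larson and L.~Rolen. Upper bounds for the number of number
fields with alternating Galois group. arXiv:1107.1182.

\bibitem{LOT} R.~J. Lemke Oliver and F.~Thorne. Upper bounds on number
fields of given degree and bounded discriminant. \emph{Duke Math. J.},
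171:3077--3087, 2022.

\bibitem{LS} M.~W. Liebeck and J.~Saxl. Minimal degrees of primitive
permutation groups, with an application to monodromy groups of covers of
Riemann surfaces. \emph{Proc. London Math. Soc. (3)}, 63:266--314, 1991.

\bibitem{Me} T.~Meilin. Orthogonality of the M\"obius function to
polynomials with applications to linear equations in primes over
$\FF_p[x]$. arXiv:2402.02480.

\bibitem{MR} L.~Mili\'cevi\'c and \v{Z}.~Randjelovi\'c. M\"obius function is
strongly orthogonal to polynomial phases over $\FF_p[t]$. arXiv:2512.17633.

\bibitem{OD} A.~O'Desky. Integral points on singular toric varieties and
cyclic normal polynomials. arXiv preprint, October 2024.

\bibitem{Saw} W.~Sawin. Square-root cancellation for sums of factorization
functions over short intervals in function fields. \emph{Duke Math. J.},
170:997--1026, 2021.

\bibitem{Sch} W.~M. Schmidt. Number fields of given degree and bounded
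discriminant. \emph{Ast\'erisque}, 228:189--195, 1995.

\bibitem{Ser} J.-P. Serre. \emph{Topics in Galois theory}. A K Peters,
second edition, 2008.

\bibitem{vdW} B.~L. van der Waerden. Die Seltenheit der reduziblen
Gleichungen und der Gleichungen mit Affekt. \emph{Monatsh. Math. Phys.},
43:133--147, 1936.

\end{thebibliography}

\end{document}
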